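\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\newcommand{\QED}{\hfill$\square$\vspace{.5em}}
\newtheorem{claim}{Claim}[section]
\newtheorem{theorem}[claim]{Theorem}
\newtheorem{proposition}[claim]{Proposition}
\newtheorem{lemma}[claim]{Lemma}
\newtheorem{example}[claim]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{The geometric mean of chords, with application to a problem of
Erd\H{o}s, Herzog and Piranian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
\noindent {\small We ask how $n$ points of the plane, no two of them
farther apart than $2$, should be placed to maximize the product of
their mutual distances. Erd\H{o}s, Herzog and Piranian proposed the
regular polygon in 1958, and this is known to be wrong for even
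$n\ge4$. We reduce the question to inequalities for means of chords
and prove that for every odd $n$ the regular polygon is the unique
maximizer. The same argument shows that the product over ordered
pairs is less than $\e^{\pi^2/8}n^n$ for all $n$, and this constant
is optimal. We close with some remarks on even $n$.}
\end{quote}


\section{Introduction}

Extremal problems for point sets of given diameter are easy to state,
but their answers are often not the symmetric ones. This note is
about the quantity
 $$
 \Delta(z_1,\dots,z_n):=\prod_{j\ne k}|z_j-z_k|\,,\qquad z_j\in\C\,,
 $$
and its maximum $D_n$ under the constraints $|z_j-z_k|\le2$. In
algebra $\Delta$ is the modulus of the discriminant of
$\prod_j(z-z_j)$. In two-dimensional electrostatics $-\log\Delta$ is
the energy of $n$ equal charges, every pair of which is here tied
together by a thread of length $2$.

Erd\H{o}s, Herzog and Piranian \cite{EHP} asked whether the maximum
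is attained by the regular $n$-gon; the question is No.~1045 in the
collection \cite{Bl}. Danzer and Pommerenke \cite{DP} showed that the
answer is negative for every even $n\ge4$. What remained was the
conjecture that
 \begin{equation} \label{conj}
 D_n=n^n\Big(\cos\frac{\pi}{2n}\Big)^{-n(n-1)}
 \qquad\text{for odd } n\,,
 \end{equation}
which is the value for the regular polygon. The upper bounds in
\cite{Po, DP} exceed $n^n$ by factors $\e^{O(n)}$ and $\e^{o(n)}$,
respectively. More recently, configurations that beat the regular
polygon by a constant factor have been found for even $n$
\cite{So, CDDHT}, and \cite{CDDHT} also studies the structure of
maximizers. These works are cited from memory. We further recall,
without a precise reference, an announcement from 2026 of a solution
for all $n$ beyond an extremely large threshold. Here we prove
(\ref{conj}), with uniqueness, for \emph{every} odd $n$, and we use
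none of these results.

The method starts from the treatment of charged and leaky loops by
Exner, Harrell and Loss \cite{EHL}; the mean-chord inequalities used
there go back to L\"uk\H{o} \cite{Lu}, see also \cite{ACFGH}. One
sorts the chords by the length of the arc they span, computes their
quadratic means by Parseval's relation, and reaches the kernel of
interest by convexity. This works directly for equilateral polygons.
A bound on the diameter, however, controls only the sum of the sides
of a polygon, and not the sum of their squares.

We therefore use the Fourier argument to compare long chords with
shorter ones, and add a second mean-chord inequality, which leads
from the shorter chords down to the perimeter by repeated halving.
Both steps make errors when chords of equal span have unequal
lengths. We shall see that the concavity of the logarithm is strong
enough to pay for them.


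\section{Mean-chord inequalities} \label{geom}

Let $\Gamma$ be a convex polygon with vertices $z_j$, $j\in\Z_n$,
listed counterclockwise, no three of them collinear. Put
$\theta=\pi/n$ and $m=\lfloor n/2\rfloor$, and let $\CC$ be the
regular polygon with vertices $\e^{2ij\theta}$. We call $\Gamma$
\emph{admissible} if its perimeter is at most $2n\sin\theta$ and its
diameter is at most $2\sin m\theta$; these are the values for $\CC$.
Until Theorem~\ref{mean} we suppose that $n\ge5$.

The chords of span $u=1,\dots,m$ are compared with those of $\CC$
through
 $$
 r_{j,u}:=\frac{|z_{j+u}-z_j|}{2\sin u\theta}\,,\qquad
 \av{f}{u}:=\frac1n\sum_{j\in\Z_n}f(r_{j,u})\,.
 $$
We write $e_u:=\av{r}{u}-1$, $N_u:=\av{r^2}{u}$ and
$k_u:=\cot u\theta$. For an admissible polygon,
 \begin{equation} \label{adm}
 e_1\le0\,,\qquad N_m\le1\,,\qquad r_{j,u}\le 1/\sin u\theta\,.
 \end{equation}
The symbol $\sum'$ denotes the sum over $1\le u\le m$, in which the
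term $u=n/2$, if present, is halved.

The spans will be weighted by
 \begin{gather*}
 g_u:=\max\{G(\sin u\theta),0\}\,,\qquad \kappa_u:=g_u-1\,,\\
 G(s):=1+3.5\,s^2-11\,s^4+6.4\,s^6\,.
 \end{gather*}
The polynomial is chosen so that
 \begin{equation} \label{T}
 G(\sin x)-1=T(x)\sin^2x\,,\qquad T(x):=0.4+2.3\cos2x+0.8\cos4x\,.
 \end{equation}
Let us record the other properties of $G$ that we need.

\begin{lemma} \label{G}
Let $s\in(0,1]$ and $c=\sqrt{1-s^2}$. Then

\noindent (a) $-0.12\le G(s)\le1.32$ and
$G(s)-1\le\min\{3.5\,s^2,\,0.79\,s\}$;

\noindent (b) $G(s)\le3.64-4s$ for $s\le0.91$, and $G(s)<0$ for
$s\ge0.91$;

\noindent (c) $G(s)\le R(s):=2-2(1-c)/(sc)$ for $s\le0.6$.
\end{lemma}
{\sl Proof:} The critical points of $G$ solve
$3.5-22s^2+19.2s^4=0$, and its extreme values are $1.311\dots$ and
$-0.115\dots$. The maximum of $(G(s)-1)/s$ is $0.787\dots$, attained
at the smaller root of $3.5-33s^2+32s^4=0$. This gives (a).

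Since $G''=7-132s^2+192s^4$, the function is concave on $[s_1,s_2]$
and convex on $[s_2,1]$, where $s_1=0.240\dots$ and
$s_2=0.793\dots$. We have $G(0.725)=0.7300\dots$ and
$G'(0.725)=-4.0007\dots$, so on $[s_1,s_2]$ the tangent at $0.725$
lies below $3.64-4s$. For $s<s_1$ claim (b) follows from (a). For
$s>s_2$ it follows from convexity, because $G(0.91)<-0.01$ and
$G(1)=-0.1$.

Finally, $(1-c)/(sc)$ is a power series in $s$ with non-negative
coefficients, so $R$ is decreasing and concave. As $R(0.53)>1.32$,
claim (c) holds for $s\le0.53$. The tangent to $G$ at $0.6$ is below
$1.30$ at $s=0.53$ and below $1.14<R(0.6)=\frac76$ at $s=0.6$. Hence
it separates $G$ from $R$ on $[0.53,0.6]$. \QED

The first inequality concerns quadratic means and is proved by
Fourier expansion, as in \cite{EHL}.

\begin{proposition} \label{fourier}
If $N_m\le1$, then $\;\sum'\kappa_u(N_u-1)\ge\frac n8(1-N_m)$.
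\end{proposition}
{\sl Proof:} Write $z_j=\sum_{l\in\Z_n}a_l\,\e^{2ijl\theta}$.
Parseval's relation gives
 $$
 N_u=\sum_{l\ne0}|a_l|^2\,\frac{\sin^2lu\theta}{\sin^2u\theta}
 \;\ge\;\Omega:=|a_1|^2+|a_{-1}|^2\,.
 $$
By orthogonality, and because $n\ge5$,
 $$
 {\sum}'\,T(u\theta)\sin^2lu\theta=\frac n4\times
 \begin{cases} -0.75 & \text{if } l=\pm1\,,\\
 0 & \text{if } l=\pm2\,,\\
 0.4 & \text{for the other } l\ne0\,. \end{cases}
 $$
From (\ref{T}) and Lemma~\ref{G}(a) we know that
$0\le\kappa_u-T(u\theta)\sin^2u\theta\le0.12$. Therefore
 $$
 {\sum}'\kappa_u(N_u-\Omega)\ge\sum_{l\ne0,\pm1}|a_l|^2\,
 {\sum}'\,T(u\theta)\sin^2lu\theta\ge0\,,
 $$
and $\sum'\kappa_u\le-0.1875\,n+0.06\,n\le-n/8$. It remains to write
$N_u-1=(N_u-\Omega)-(1-\Omega)$ and to use $\Omega\le N_m\le1$. \QED

The second inequality concerns linear means. Its error term is
expressed by
 \begin{equation} \label{H}
 H_\omega(r):=\max_{0\le B\le\pi/2}
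 \Big\{B-\omega+r\,\frac{\cos B-\cos\omega}{\sin\omega}\Big\}\,,
 \qquad 0<\omega<\frac\pi2\,.
 \end{equation}

\begin{proposition} \label{triangle}
Let $v,w\ge1$ and $u=v+w\le m$. Then
 $$
 (k_v+k_w)\,e_u\le k_we_v+k_ve_w
 +\av{H_{w\theta}}{v}+\av{H_{v\theta}}{w}\,.
 $$
\end{proposition}
{\sl Proof:} To the chord $z_jz_{j+v}$ we attach the angles
 $$
 \alpha_j:=\angle\,z_{j+v}z_jz_{j+u}\,,\qquad
 \beta_j:=\angle\,z_jz_{j+v}z_{j-w}\,,\qquad
 B_j:=\tfrac12(\alpha_j+\beta_j)\,.
 $$
Primes will denote the same angles with $v$ and $w$ interchanged. The
points $z_{j-w},z_j,z_{j+v},z_{j+u}$ form a convex quadrilateral, and
$\alpha_j,\beta_j$ are two angles of a triangle cut off by its
diagonals. Hence $B_j<\pi/2$ and
$\cos\alpha_j+\cos\beta_j\le2\cos B_j$, and likewise for the primed
angles.

The chord $z_jz_{j+u}$ is the base of the triangle with apex
$z_{j+v}$, whose base angles are $\alpha_j$ and $\beta'_{j+v}$. It is
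also the base of the triangle with apex $z_{j+w}$, whose base angles
are $\alpha'_j$ and $\beta_{j+w}$. We project the other sides of both
triangles onto the base and sum over $j$, obtaining
 \begin{equation} \label{proj}
 \sin u\theta\sum_jr_{j,u}\le\sin v\theta\sum_jr_{j,v}\cos B_j
 +\sin w\theta\sum_jr_{j,w}\cos B'_j\,.
 \end{equation}

Next we check that the total of the angles does not depend on
$\Gamma$:
 \begin{equation} \label{angles}
 \sum_j(B_j+B'_j)=\pi u\,.
 \end{equation}
Let $\gamma_j$ be the exterior angle of $\Gamma$ at $z_j$, and put
$\varphi_j(l)=\angle\,z_{j+1}z_jz_{j+l}$ and
$\psi_j(l)=\angle\,z_{j-1}z_jz_{j-l}$. The angle sum of the polygon
$z_j\dots z_{j+l}$ gives
$\varphi_j(l)+\psi_{j+l}(l)=\gamma_{j+1}+\dots+\gamma_{j+l-1}$, so
$\sum_j(\varphi_j(l)+\psi_j(l))=2\pi(l-1)$. The base angles of the
triangle $z_{j-v}z_jz_{j+w}$ add up to its exterior angle at $z_j$,
which is $\gamma_j+\varphi_j(w)+\psi_j(v)$. Summing over both families
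of triangles we get $4\pi+2\pi(v-1)+2\pi(w-1)=2\pi u$, and this is
(\ref{angles}).

By definition (\ref{H}),
 $$
 r\cos B_j\le r\cos w\theta
 +\big(H_{w\theta}(r)-B_j+w\theta\big)\sin w\theta\,,
 $$
and the same holds for $B'_j$ with $v$ in place of $w$. We insert this
into (\ref{proj}) and divide by $n\sin v\theta\sin w\theta$. The
angles cancel by (\ref{angles}), and the claim follows because
$\sin u\theta=(k_v+k_w)\sin v\theta\sin w\theta$. \QED


\section{The geometric mean of chords} \label{logmean}

The concavity of the logarithm will be measured by
 $$
 J_\kappa(r):=r-1-\log r-\tfrac12\kappa\,(r-1)^2\,.
 $$
We first compare it with $H_\omega$. Put $h(\omega):=0.45+0.75\,\omega$.

\begin{lemma} \label{HJ}
Let $0<\omega<\pi/4$. Then
 $$
 H_\omega(r)\le J_0(r)\tan\omega\quad\text{for } r\ge1\,,\qquad
 H_\omega(r)\le\frac{h(\omega)\,J_{0.32}(r)}{1-\tan\omega}
 \quad\text{for } 0<r\le1\,.
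 $$
\end{lemma}
{\sl Proof:} Put $s=\sin\omega$. The maximum in (\ref{H}) is attained
at $B=\pi/2$ if $r\le s$, and at $\sin B=s/r$ otherwise. Thus
$H_\omega(1)=H_\omega'(1)=0$, and
 $$
 H_\omega(r)=\frac\pi2-\omega-r\cot\omega\quad(r\le s)\,,\qquad
 H_\omega''(r)=\frac{s}{r^2\sqrt{r^2-s^2}}\quad(r>s)\,.
 $$
For $r\ge1$ we have $H_\omega''\le J_0''\tan\omega$, which proves the
first claim.

For the second, let $\rho=\rho(\omega):=h(\omega)/(1-\tan\omega)$ and
$\Phi:=\rho J_{0.32}-H_\omega$. On $(s,1]$ the function
 $$
 r^2\Phi''(r)=\rho\,(1-0.32\,r^2)-s\,(r^2-s^2)^{-1/2}
 $$
is concave and tends to $-\infty$ as $r\to s$. It is positive at
$r=1$, because $0.68\,h>\frac14\ge(1-\tan\omega)\tan\omega$. Hence
$\Phi$ is first concave and then convex on $[s,1]$. Since
$\Phi(1)=\Phi'(1)=0$, it is enough to prove $\Phi\ge0$ on $(0,s]$.

There $r<0.75$, so $J_{0.32}(r)\ge1.2\,r-1.16-\log r$, and the right
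side is positive for all $r>0$. Consequently
$\Phi\ge F(\rho,\cot\omega)+\omega-\pi/2$, where
 $$
 F(\rho,k):=\min_{r>0}\big\{\rho\,(1.2\,r-1.16-\log r)+kr\big\}
 =\rho\,\big[\log(1.2+k/\rho)-0.16\big]\,.
 $$
The function $F$ is concave, and increasing in both variables. The
functions $\rho(\omega)$ and $\cot\omega$ are convex. If we replace
them by their tangent lines at a point $\omega_0$, we therefore get a
concave minorant of $F(\rho,\cot\omega)+\omega$, which needs to be
checked only at the ends of an interval. Its values, rounded down,
are as follows.
 \begin{center} \small
 \begin{tabular}{l|ccccc}
 interval & $[0,.13]$ & $[.13,.22]$ & $[.22,.32]$ & $[.32,.46]$
 & $[.46,.69]$ \\
 $\omega_0$ & $.10$ & $.18$ & $.27$ & $.38$ & $.54$ \\ \hline
 left end & 1.605 & 1.606 & 1.585 & 1.584 & 1.579 \\
 right end & 1.604 & 1.579 & 1.584 & 1.586 & 1.582
 \end{tabular}
 \end{center}
All of them exceed $\pi/2$. For $\omega\ge0.69$ we have $\rho>5.5$ and
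$\cot\omega>1$, and $F(5.5,1)+0.69>1.58$. \QED

We shall apply Proposition~\ref{triangle} with
$v=\lfloor u/2\rfloor$ and $w=\lceil u/2\rceil$, multiplied by a
factor $p_u\ge0$. Put $p_u=0$ for $u=1$ and for $u>m$. Define
$p_m,p_{m-1},\dots,p_2$ in turn by
 \begin{equation} \label{flow}
 (k_v+k_w)\,p_u=g_u+I_u\,,\qquad
 I_u:=p_{2u-1}k_{u-1}+2p_{2u}k_u+p_{2u+1}k_{u+1}\,.
 \end{equation}
Here and below, terms with a vanishing factor $p$ are omitted. Let
$\lambda_v:=1-\tan v\theta$ if $v\theta<\pi/4$, and $\lambda_v:=0$
otherwise. Let $\varepsilon_u:=0.6/(u^2-1)$ for even $u$, and
$\varepsilon_u:=0$ for odd $u$.

\begin{lemma} \label{mult}
For $u\ge2$ we have $\;p_u\le\frac12(1+\varepsilon_u)\,
\lambda_{\lfloor u/2\rfloor}\lambda_{\lceil u/2\rceil}$.
\end{lemma}
{\sl Proof:} We use downward induction on $u\le m$, and write
$x=u\theta$, $s=\sin x$, $c=\cos x$. By Lemma~\ref{G}(b), $p_u=0$
whenever $s\ge0.91$, and in particular whenever $x\ge1.144$. So let
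$s<0.91$. Then $w\theta\le\frac23x<\pi/4$, and we have to show that
 $$
 Y:=\tfrac12(1+\varepsilon_u)\lambda_v\lambda_w(k_v+k_w)\ge g_u+I_u\,.
 $$
The addition formulae give
 \begin{equation} \label{Y}
 Y=\frac{2(1-s)}{s}+\frac2s\times
 \begin{cases} \varepsilon_u\,(1-s) & \text{for even } u\,,\\[.3em]
 Q\,\Big(1-s-\dfrac{s^2}{1+\cos\theta}\Big) & \text{for odd } u\,,
 \end{cases}
 \end{equation}
where $Q:=\sin^2\theta/(s^2-\sin^2\theta)$. Since $s\le u\sin\theta$,
we have $Q\ge1/(u^2-1)$. Note also that $1/(1+\cos\theta)\le0.51$ if
$n\ge12$. By the induction hypothesis,
 \begin{equation} \label{I}
 I_u\le\tfrac12\lambda_u\big[\lambda_{u-1}k_{u-1}
 +2(1+\varepsilon_{2u})\lambda_uk_u+\lambda_{u+1}k_{u+1}\big]\,.
 \end{equation}

Suppose first that $(2u-1)\theta\ge1.144$, so that $I_u=0$. By
Lemma~\ref{G}(b) it suffices to have $Y\ge3.64-4s$. If $u$ is even, or
if $u$ is odd and $x\le\pi/4$, the last term of (\ref{Y}) is
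non-negative, and $2/s+4s\ge4\sqrt2>5.64$ gives the result. If
$u\ge5$ is odd and $x>\pi/4$, then $\sin\theta\le x/5<0.252\,s$, so
$Q<0.07$. When the last term of (\ref{Y}) is negative, we then get
 $$
 s\,(Y-3.64+4s)\ge4s^2-5.64\,s+2-0.14\,(0.51\,s^2+s-1)>0\,,
 $$
because this quadratic has a negative discriminant. This leaves $u=3$
with $n=9,10,11$.

Suppose next that $(2u-1)\theta<1.144$ and $(u+1)\theta\le\pi/4$. Then
$x<0.64$, so $s<0.6$, and in (\ref{I}) we have $\lambda_lk_l=k_l-1$.
The function $1/x-\cot x$ is convex, whence
$k_{u-1}+k_{u+1}-2k_u\le2/(x(u^2-1))$. Moreover, $\lambda_u\le1-s$,
$\;k_u-1\le(1-s)/s$ and $\varepsilon_{2u}\le0.15/(u^2-1)$. As
$2\lambda_u(k_u-1)=2/(sc)-4$, we arrive at
 $$
 I_u\le\frac2{sc}-4+\frac{(1-s)\big(1+0.15(1-s)\big)}{s\,(u^2-1)}\,.
 $$
The last term here is at most the last term of (\ref{Y}). For even $u$
this is because $1.15\le1.2$. For odd $u$ it follows from
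$(1-s)(1-0.15(1-s))\ge1.02\,s^2$, which holds at $s=0.6$ and hence for
smaller $s$. Thus $Y-I_u\ge R(s)\ge g_u$ by Lemma~\ref{G}(c).

The remaining possibility, $(2u-1)\theta<1.144$ and
$(u+1)\theta>\pi/4$, occurs only for $u=2$ with $n=9,10,11$ and for
$u=3$ with $n=14,15$. In the eight cases left over we evaluate $Y$
(rounded down), and $g_u$ and the right side of (\ref{I}) (rounded
up).
 \begin{center} \small
 \begin{tabular}{c|ccc|ccccc}
 $u$ & 2 & 2 & 2 & 3 & 3 & 3 & 3 & 3 \\
 $n$ & 9 & 10 & 11 & 9 & 10 & 11 & 14 & 15 \\ \hline
 $Y$ & 1.333 & 1.683 & 2.039 & .201 & .411 & .626 & 1.291 & 1.518 \\
 $g_u$ & 1.020 & 1.161 & 1.244 & .138 & .374 & .604 & 1.075 & 1.161 \\
 (\ref{I}) & .173 & .392 & .637 & 0 & 0 & 0 & .162 & .276
 \end{tabular}
 \end{center}
In each column $Y$ exceeds the sum of the two entries below it. \QED

We can now bound the geometric mean of all the chords. Recall that
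$\Delta(\CC)=n^n$.

\begin{theorem} \label{mean}
Let $n\ge3$. Every admissible polygon satisfies
$\Delta(\Gamma)\le n^n$, with equality only if $\Gamma$ is congruent
to $\CC$.
\end{theorem}
{\sl Proof:} For $n=3,4$ we apply the inequality of arithmetic and
geometric means to the sides, and bound the diagonals by the diameter.
Let $n\ge5$. The identity
 $$
 \log r=(1+\kappa)(r-1)-\tfrac12\kappa\,(r^2-1)-J_\kappa(r)\,,
 $$
used with $\kappa=\kappa_u$ for the chords of span $u$, yields
 \begin{equation} \label{split}
 \frac1{2n}\log\frac{\Delta(\Gamma)}{n^n}
 ={\sum}'g_ue_u-\frac12{\sum}'\kappa_u(N_u-1)
 -{\sum}'\av{J_{\kappa_u}}{u}\,.
 \end{equation}
The middle sum is handled by Proposition~\ref{fourier}. For the first
one, we multiply Proposition~\ref{triangle} by $p_u$ and add over
$u=2,\dots,m$. By (\ref{flow}) the result is
 $$
 \sum_{u=2}^m(g_u+I_u)\,e_u\le\sum_{v=1}^m\big(I_ve_v+\av{E_v}{v}\big)\,,
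 $$
where
 $$
 E_v:=p_{2v-1}H_{(v-1)\theta}+2p_{2v}H_{v\theta}
 +p_{2v+1}H_{(v+1)\theta}\,.
 $$
We have $e_1\le0$, and both $g_v$ and $E_v$ vanish if $v=n/2$. Hence
$\sum'g_ue_u\le\sum'\av{E_v}{v}$, and (\ref{split}) becomes
 \begin{equation} \label{final}
 \frac1{2n}\log\frac{\Delta(\Gamma)}{n^n}
 \le-\frac n{16}(1-N_m)-{\sum}'\av{J_{\kappa_v}-E_v}{v}\,.
 \end{equation}

Put $\omega=v\theta$ and $s=\sin\omega$. We claim that
 \begin{equation} \label{pay}
 E_v(r)<J_{\kappa_v}(r)\qquad\text{for } 0<r\le1/s\,,\;\; r\ne1\,.
 \end{equation}
By Lemma~\ref{mult}, only functions $H_{l\theta}$ with $l\theta<\pi/4$
occur in $E_v$, so Lemma~\ref{HJ} applies to them. Also
$\varepsilon_2=0.2$, and $\varepsilon_{2v}\le0.04$ for $v\ge2$.

Let $r<1$, so that $J_{0.32}(r)>0$. If $\lambda_v=0$, then $E_v=0$.
Otherwise the two lemmas and the linearity of $h$ give
 $$
 \frac{E_v(r)}{J_{0.32}(r)}\le
 \begin{cases} (2+\varepsilon_{2v})\,\lambda_vh(\omega)
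 & \text{if } v\ge2\,,\\
 \lambda_1\big(2.2\,h(\omega)-0.225\big) & \text{if } v=1\,.
 \end{cases}
 $$
Since $h(\omega)<1.04$, both expressions are at most
$2.04\,(1-\omega)h(\omega)\le2.04\cdot0.48<1$. As $\kappa_v\le0.32$,
this proves (\ref{pay}) for $r<1$.

Let $1<r\le1/s$. We use $\lambda_l\tan l\theta\le\frac14$ and
$\lambda_v\le1-s$ in the two lemmas, and find
$E_v(r)\le0.51\,(1-s)J_0(r)$. The elementary bound
$\log(1+y)\le y-3y^2/(6+4y)$ for $y\ge0$ shows that
 $$
 \tfrac12(r-1)^2\le\tfrac13(1+2r)\,J_0(r)\le\frac{s+2}{3s}\,J_0(r)\,.
 $$
It is therefore enough to have
 $$
 0.51\,(1-s)+\frac{s+2}{3}\cdot\frac{\max\{\kappa_v,0\}}{s}<1\,.
 $$
By Lemma~\ref{G}(a) the last fraction is at most $0.63$ for
$s\le0.18$, and at most $0.79$ for all $s$. The left side is thus
below $0.97$ for $s\le0.18$ and below $0.993$ for $s\ge0.18$. This
proves (\ref{pay}).

Both sides of (\ref{pay}) vanish at $r=1$. In view of (\ref{adm}), the
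right side of (\ref{final}) is therefore negative unless all
$r_{j,u}$ equal $1$. In that case $\Gamma$ is congruent to $\CC$. \QED


\section{An isodiametric problem for the discriminant} \label{erdos}

We return to the question of the introduction. The link with
Theorem~\ref{mean} is Reinhardt's inequality \cite{Re}: a convex
$n$-gon of diameter $d$ has perimeter at most $2nd\sin\frac{\pi}{2n}$.

\begin{theorem} \label{mainthm}
Let $n\ge3$, and let $z_1,\dots,z_n\in\C$ satisfy $|z_j-z_k|\le2$ for
all $j,k$. Then
 \begin{equation} \label{bound}
 \prod_{j\ne k}|z_j-z_k|\le n^n\Big(\cos\frac\pi{2n}\Big)^{-n(n-1)}
 <\e^{\pi^2/8}\,n^n\,.
 \end{equation}
Equality holds in the first inequality if and only if $n$ is odd and
the points are the vertices of a regular $n$-gon of diameter $2$.
\end{theorem}
{\sl Proof:} By compactness a maximizer exists, and its points are
distinct. The reduction to convex position is known \cite{CDDHT} and
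short. If some $z_j$ were at distance less than $2$ from all the other
points, the maximum modulus principle for $\prod_{k\ne j}(z-z_k)$
would allow us to increase $\Delta$ by moving $z_j$. So each $z_j$
lies on the boundary of a disc of radius $2$ that contains all the
points, and it is therefore a vertex of their convex hull.

Let $\Gamma$ be this hull, scaled by $\cos\frac\theta2$. Its diameter
is at most $2\cos\frac\theta2\le2\sin m\theta$. By Reinhardt's
inequality its perimeter is at most
$4n\cos\frac\theta2\sin\frac\theta2=2n\sin\theta$. Thus $\Gamma$ is
admissible, and Theorem~\ref{mean} gives the first inequality in
(\ref{bound}). Equality requires $\Gamma$ to be congruent to $\CC$.
This is possible exactly when $\cos\frac\theta2=\sin m\theta$, that
is, when $n$ is odd. For the second inequality put $y=\pi/2n$; then
$-\log\cos y\le y^2/(2-y^2)<y^2/(2-2/n)$. \QED

In particular, (\ref{conj}) holds, and $D_n/n^n\to\e^{\pi^2/8}$ along
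the odd integers. The constant in (\ref{bound}) is therefore optimal.


\section{The product of distances when $n$ is even} \label{even}

For even $n$ the preceding section does not determine $D_n$. The
regular polygon then has less than the largest perimeter compatible
with its diameter, and other shapes can profit from the difference.

\begin{example}
{\rm (See \cite{DP}.) Take an equilateral triangle of side $2$, and
add the point at distance $2$ from one vertex on the axis of symmetry,
beyond the opposite side. Four of the distances equal $2$, and the
other two equal $4\sin\frac\pi{12}$. Hence
$\Delta=4096\,(7-4\sqrt3)\approx294.08$, while the square gives $256$.}
\end{example}

Nor is (\ref{bound}) asymptotically sharp along the even integers, as
one sees by keeping the first term in (\ref{final}).

\begin{proposition}
For even $n\ge6$,
 $$
 D_n\le n^n\Big(\cos\frac\pi{2n}\Big)^{-n(n-1)}
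 \exp\Big(-\frac{n^2}{8}\sin^2\frac\pi{2n}\Big)\,.
 $$
\end{proposition}
{\sl Proof:} Now $\sin m\theta=1$, so the polygon $\Gamma$ in the
proof of Theorem~\ref{mainthm} has $N_m\le\cos^2\frac\theta2$. The
claim follows from (\ref{final}) and (\ref{pay}). \QED

Along the even integers we thus have
$\limsup D_n/n^n\le\e^{3\pi^2/32}\approx2.52$, compared with the limit
$\e^{\pi^2/8}\approx3.43$ along the odd ones. We do not expect the
former constant to be sharp. We also do not know whether
Theorem~\ref{mean} remains true if only the perimeter is bounded; the
diameter entered the proof through the last two inequalities in
(\ref{adm}).


\end{document}
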